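\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amssymb,amsfonts}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\bp}{\mathbb{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}

\begin{document}
\title[K-polystable limits of moduli of bundles]{On the K-polystable limits of moduli spaces of rank two bundles over reducible curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
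We determine the K-polystable limit of the moduli space of rank two bundles
with fixed determinant when the curve degenerates to any curve of compact type
whose components have genus at least two or are elliptic tails. The limit is
obtained from the bundles which have odd degree on the smaller side of each
node. We also prove a Torelli type theorem for these limits.
\end{abstract}
\maketitle

\section{Introduction}

Let $\Sigma$ be a smooth complex projective curve of genus $g\geq 3$ and let $L$
be a line bundle on it. The moduli space $SU_\Sigma(2,L)$ of semistable bundles of
rank $2$ and determinant $L$ is a Fano variety of dimension $3g-3$, which depends
on $L$ only through the parity of its degree. In odd degree it determines $\Sigma$,
by the theorem of Mumford and Newstead \cite{MN}.

Suppose that $\Sigma$ degenerates to two smooth curves meeting at a node. In odd
degree, Nagaraj and Seshadri \cite{NS} construct a limit of $SU_\Sigma(2,L)$ with two
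smooth components. Basu \cite{Ba} extends the Mumford--Newstead isomorphism across
this degeneration and proves a Torelli theorem for the limit. Conformal blocks give
other limits, which are irreducible \cite{BG,MY}. All these limits involve a choice,
such as a polarisation of the nodal curve or an extension of $L$.

A family of K-semistable Fano varieties has a limit which involves no choice, namely
its unique K-polystable limit \cite{BX,LXZ}. For smooth Fano varieties this is the
limit of the K\"ahler--Einstein metrics. In odd degree, $SU_\Sigma(2,L)$ was shown to be
K-stable by Keller for general $\Sigma$ (see \cite{XZ}) and by Cheltsov and Ross
\cite{CR} for all $\Sigma$. Xu and Zhuang \cite[Problem 9(2)]{XZ} ask for a modular
description of the K-polystable limits. We give one in rank $2$ over every boundary
divisor $\Delta_h$, $h\geq1$, of $\overline M_g$, and over many deeper strata, with no
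generality assumption on the components or the nodes.

Let $C$ be a reducible nodal curve of compact type and genus $g\geq3$, with
components $C_i$ of genus $g_i$. Let $\xi$ be a line bundle on $C$, of degree $d_i$ on
$C_i$. We assume throughout that
\begin{equation}\label{star}
\text{for each $i$, either $g_i\geq2$, or $g_i=1$ and $d_i$ is odd.}
\end{equation}
Let $\cB$ be the smooth stack of rank $2$ vector bundles on $C$ with determinant
$\xi$, and set
\[
R=\bigoplus_{m\geq0}R_m,\qquad R_m=H^0(\cB,\omega_{\cB}^{-m}),\qquad X(C,\xi)=\Proj R .
\]
A node $e$ divides $C$ into two \emph{sides}. If they have genera $h,h'$ and $\xi$ has
total degrees $d,d'$ on them, we put
\[
\sigma_e=\frac{(-1)^{d+1}}{h}+\frac{(-1)^{d'+1}}{h'} .
\]
Thus $\sigma_e\geq0$ means that $\xi$ has odd degree on a side of genus at most $g/2$.
We have $\sigma_e=0$ exactly when $h=h'$ and $\deg\xi$ is odd, which happens for at most
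one node. The gluing at $e$ defines a filtration of $R$ (see \S\ref{decomp}), whose
graded ring we denote by $\gr_eR$. Our main result is the following.

\begin{theorem}\label{main}\
\begin{enumerate}
\item $X(C,\xi)$ is a klt Fano variety. If $(C,\xi)$ is the special fibre of a
one-parameter family $(\Sigma_t,L_t)$ of smooth curves with line bundles, then
$X(C,\xi)$ is the special fibre of a $\Q$-Gorenstein family with general fibre
$SU_{\Sigma_t}(2,L_t)$.
\item $X(C,\xi)$ is K-semistable if and only if $\sigma_e\geq0$ for every node $e$.
\item $X(C,\xi)$ is K-polystable if and only if $\sigma_e>0$ for every node $e$. If it
is K-semistable and $\sigma_e=0$, its K-polystable degeneration is $\Proj\gr_eR$.
\end{enumerate}
\end{theorem}

In particular the obvious choice $\xi=\cO_C$ always gives a K-unstable limit. The
correct choice gives the following.

\begin{corollary}\label{limit}
Suppose that each component of $C$ has genus at least $2$ or is an elliptic tail,
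and fix $d\in\Z$. There is a $\xi$ of degree $d$ with all $\sigma_e\geq0$. For any family
of smooth curves $\Sigma_t$ tending to $C$ and line bundles $L_t$ of degree $d$, the limit
of $SU_{\Sigma_t}(2,L_t)$ in the K-moduli space is $X(C,\xi)$, unless some $\sigma_e$
vanishes, in which case it is $\Proj\gr_eR$. For $d$ odd it is also the Gromov--Hausdorff
limit of the K\"ahler--Einstein metrics.
\end{corollary}

The Jacobian of $C$ forgets the position of the nodes. For two components we show
that the K-polystable limit remembers it, and we compare this limit with that of
Nagaraj and Seshadri.

\begin{theorem}\label{torelli}
Let $C$ have two components, both of genus at least $2$, and let $\sigma_e>0$ at its node.
\begin{enumerate}
\item If $\deg\xi$ is odd, $X(C,\xi)$ is the anticanonical model of one component of
the Nagaraj--Seshadri space, namely the one whose bundles have odd degree on the
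curve of smaller genus.
\item If $(C',\xi')$ is another such pair and $X(C,\xi)\simeq X(C',\xi')$, then $C\simeq C'$.
\end{enumerate}
\end{theorem}

Part (1) of Theorem \ref{main} is close to results of \cite{BG,MY}, and we prove it in
the Appendix. For parts (2) and (3) we take three ideas from the work of Cheltsov and
Ross on smooth curves: a Lefschetz argument which puts a Prym variety in the centre of
a destabilising valuation, Hecke curves with both ends on that Prym variety, and
differential operators whose symbols are quadratic Hitchin Hamiltonians. The nodes
bring two further problems. They carry valuations with $\beta$-invariant very close to
zero, so the estimates must be exact in those directions; this forces us to find a point
of the centre at which every gluing degenerates (Section \ref{centres}). The Prym
symmetry then controls only one of the two flags at each node, and the other needs a
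different argument (\S\ref{freeflag}).

We do not treat rational components, non-separating nodes or higher rank, so the
problem of Xu and Zhuang is not settled here in full.

\section{Preliminaries}

\subsection{Notation}
\begin{itemize}
\item We write $X=X(C,\xi)$. All stacks of bundles have fixed determinant and are
rigidified by the automorphisms $\pm1$.
\item $\cB_i$ is the stack of rank $2$ bundles on $C_i$ with determinant $\xi|_{C_i}$,
and $M_i\supset M_i^s$ are the moduli spaces of semistable and of stable bundles.
\item $\cP_i\to\cB_i$ is the stack of bundles $E$ with a line (a \emph{flag}) in $E_e$ for
each of the $n_i$ nodes $e\in C_i$. The relative tangent bundle of the factor $\bp(E_e)$ is $T_e$.
\item $G=J(C)[2]=\prod G_i$, where $G_i=J(C_i)[2]$. It acts by tensor product on all
these spaces, and canonically on $\omega_{\cB}$, $\omega_{\cB_i}$ and $T_e$.
\item A \emph{Hecke line} at a point $o\in C_i$ which is not a node is the $\bp^1$ of bundles
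containing a given bundle $E'$ with quotient $\C_o$, the flags being kept fixed.
\end{itemize}

\subsection{Decomposition of $R$}\label{decomp}
For integers $m$ and $s=(s_e)$ let
\[
L_{m,s}=\omega_{\cB_i}^{-m}\otimes\bigotimes_{e\in C_i}T_e^{s_e},\qquad R^i_{m,s}=H^0(\cP_i,L_{m,s}).
\]
As the dual graph of $C$ is a tree, $\cB\to\prod\cB_i$ is a fibration with one factor
$PGL_2$ for each node, and $\omega_\cB$ is pulled back from the base. The Peter--Weyl and
Borel--Weil theorems give
\begin{equation}\label{PW}
R_m=\bigoplus_s\ \bigotimes_iR^i_{m,s}.
\end{equation}
The product of the summands $s$ and $s'$ lies in the summands $\leq s+s'$, and its
top term is the product of sections on $\prod\cP_i$. So $R$ is filtered by each $s_e$.
This defines $\gr_eR$.

\begin{fact}[\cite{BL,LS,Pa}]\label{verlinde}
The classes $\omega_{\cB_i}$ and $T_e$ form a basis of $\mathrm{Pic}(\cP_i)_\Q$. The bundle
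$L_{m,s}$ has level $4m$, and degree $4m$ on Hecke lines. The space $R^i_{m,s}$ is zero
unless $0\leq s_e\leq2m$ for all $e\in C_i$. In that range, with $\kappa=4m+2$,
\[
\dim R^i_{m,s}=\Big(\frac\kappa2\Big)^{g_i-1}\sum_{l=1}^{\kappa-1}(-1)^{d_i(l-1)}
\frac{\prod_{e\in C_i}\sin(\pi l(2s_e+1)/\kappa)}{\sin(\pi l/\kappa)^{2g_i-2+n_i}} .
\]
\end{fact}

This formula is compatible with gluing. If we take the product over the components of a
connected subcurve and sum over the $s_e$ at its inner nodes, we get the same formula with
the genus and degree of that subcurve.

\subsection{K-stability}
For a divisorial valuation $v$ over a klt Fano variety $X$, let
$\beta(v)=A_X(v)-S_X(v)$. Here $A_X$ is the log discrepancy, and $S_X(v)$ is the limit of
the mean of $v/m$ over a basis of $H^0(-mK_X)$ compatible with $v$. We call $v$
\emph{special} if it defines a test configuration with klt Fano central fibre. We use the
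following results; see \cite{Xu} for the general theory.

\begin{fact}\label{Kfacts}
Let a finite group $G$ act on a klt Fano variety $X$.
\begin{enumerate}
\item[(a)] If $X$ is K-semistable then $\beta\geq0$. Otherwise there is a $G$-invariant
special $v$ with $\beta(v)<0$ \cite{Zh}.
\item[(b)] If $X$ is K-semistable but not K-polystable, its K-polystable degeneration is
given by a $G$-invariant special $v$ with $\beta(v)=0$ \cite{LWX2,Zh}.
\item[(c)] If $X$ is K-polystable, every divisorial $v$ with $\beta(v)=0$ comes from a
one-parameter subgroup of $\mathrm{Aut}(X)$ \cite{BX}.
\item[(d)] If $\ord_F$ is special, then $F$ is rationally connected. Moreover there is an
effective $B\sim_\Q-tK_X$ with $0<t<1$ such that $(X,B)$ is log canonical and $F$ is its
only lc place (Zhuang; see \cite[\S2.2]{CR}).
\end{enumerate}
\end{fact}

\subsection{A birational model}\label{model}
Let $S=\prod M_i^s$. Let $Y\to S$ be the fibre product, over the nodes $e=C_i\cap C_j$, of the
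$\bp^3$-bundles $\bp\mathrm{Hom}(E_{i,e},E_{j,e})$. Let $D_e\subset Y$ be the divisor on which
the map at $e$ has rank one. Then $Y\setminus\bigcup D_e$ is open in $\cB$, and $Y$ is birational
to $X$ (Proposition \ref{fano}). Kernels and images identify $\bigcap D_e$ with the part of
$\prod\cP_i$ lying over $S$.

We have $-K_{Y/S}=2\sum D_e$, and a matrix coefficient of $\mathrm{Sym}^{2s}\C^2$ on $PGL_2$
has a pole of order $s$ along the quadric in $\bp^3$. Hence $R_m\subset H^0(Y,-mK_Y)$. A section
in the summand $s$ of \eqref{PW} vanishes to order $2m-s_e$ along $D_e$, and its leading
coefficient on $\bigcap D_e$ is the corresponding element of $\bigotimes R^i_{m,s}$.

For $0\neq f\in R_m$, the number $mA(v)-v(\dv f)$ is the same on $X$ and on $Y$. So if $v$ has a
centre on $Y$ and $(f_k)$ is a basis of $R_m$ compatible with $v$, then
\begin{equation}\label{beta}
\beta(v)=A_Y(v)-\lim_{m\to\infty}\frac1{m\dim R_m}\sum_kv(\dv_Yf_k).
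\end{equation}
All such limits are over sufficiently divisible $m$.

\subsection{Fixed loci}
\begin{fact}[\cite{NR}; see also {\cite[\S2.3]{CR}}]\label{prym}
Let $0\neq a\in G_i$, let $\pi:\tilde C\to C_i$ be the associated \'etale double cover, and let
$b\in G_i$ have non-trivial Weil pairing with $a$.
\begin{enumerate}
\item[(a)] The variety $\mathcal N$ of line bundles $L$ on $\tilde C$ with
$\det\pi_*L\simeq\xi|_{C_i}$ has two components, exchanged by $b$. The points of $M_i^s$ fixed
by $a$ are the stable bundles $\pi_*L$ with $L\in\mathcal N$.
\item[(b)] If $d_i$ is odd, the fixed locus $M_i^a$ is an abelian variety of dimension $g_i-1$
with a principal polarisation $\theta$. The group $a^\perp/\langle a\rangle$ acts as its group
of $2$-torsion translations, and $b$ acts as $-1$ for a suitable origin. The normal bundle $N$
satisfies $\sum_k\mathrm{ch}(\wedge^kN^*)=4^{g_i-1}\exp(-4\theta)$.
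\end{enumerate}
\end{fact}

Each fibre of $\pi_*L$ is the sum of two fibres of $L$. We call these the \emph{eigenlines}.
They are the flags fixed by $a$.

\section{The $\beta$-invariant of a node}

On $[0,1]$ put $\varphi_1(\mu)=\pi\mu/2$ and
\[
\varphi_h(\mu)=\sum_{l\geq1}(-1)^{l-1}\frac{\sin\pi l\mu}{l^{2h-1}}\qquad(h\geq2).
\]
Then $-\varphi_{h+1}''=\pi^2\varphi_h$ and $\varphi_{h+1}(0)=\varphi_{h+1}(1)=0$. In particular
$\varphi_2$ is a multiple of $\mu(1-\mu^2)$. Also $\varphi_h\to\sin\pi\mu$ in $C^1$ as $h\to\infty$.

The \emph{density} of a side of genus $h$ is $\psi(\mu)=\varphi_h(\mu)$ if its degree is odd, and
$\psi(\mu)=\varphi_h(1-\mu)$ if its degree is even. By Fact \ref{verlinde}, the dimension which a
side of $e$ contributes to \eqref{PW} for a given $s_e$, divided by $m^{3h-2}$, converges uniformly
to a constant multiple of $\psi(s_e/2m)$. For $h\geq2$ this follows by pairing $l$ with $\kappa-l$
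and using dominated convergence. For $h=1$ the dimension is $2s_e+1$. So $\mu=s_e/2m$ is
asymptotically distributed on $R_m$ with density proportional to $\psi\psi^*$, where $\psi,\psi^*$
are the densities of the two sides.

\begin{lemma}\label{ratio}
On $(0,1)$ the $\varphi_h$ are positive, and $\varphi_{h+1}/\varphi_h$ is strictly decreasing.
\end{lemma}
\begin{proof}
We have $\varphi_{h+1}(x)=\int_0^1k(x,y)\varphi_h(y)\,dy$ with
$k(x,y)=\pi^2\min(x,y)(1-\max(x,y))$, which gives positivity. The second claim is clear for $h=1$.
For $h\geq2$ and $x<x'$,
\[
\begin{vmatrix}\varphi_{h+1}(x)&\varphi_h(x)\\ \varphi_{h+1}(x')&\varphi_h(x')\end{vmatrix}
=\iint_{y<y'}\begin{vmatrix}k(x,y)&k(x,y')\\ k(x',y)&k(x',y')\end{vmatrix}
\begin{vmatrix}\varphi_{h}(y)&\varphi_{h-1}(y)\\ \varphi_{h}(y')&\varphi_{h-1}(y')\end{vmatrix}dy\,dy'.
\]
The first factor is non-negative, and positive near $(y,y')=(x,x')$. The second is positive by induction.
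\end{proof}

\begin{proposition}\label{sign}
The number $\beta(\ord_{D_e})$ has the same sign as $\sigma_e$.
\end{proposition}
\begin{proof}
By \eqref{beta} it equals $2\bar\mu-1$, where $\bar\mu$ is the mean of $\mu$. Fix $\mu\in(1/2,1)$ and let
$r_h=\varphi_h(\mu)/\varphi_h(1-\mu)$. By Lemma \ref{ratio} the sequence $r_h$ is strictly decreasing,
and its limit is $1$. The ratio of the values of $\psi\psi^*$ at $\mu$ and at $1-\mu$ is
$r_h^{\pm1}r_{h'}^{\pm1}$, with exponent $+1$ for a side of odd degree. The logarithm of this ratio has
the sign of $\sigma_e$, and hence so does $2\bar\mu-1$.
\end{proof}

\section{Centres of invariant valuations}\label{centres}

In this section and the next we assume that $\sigma_e\geq0$ for all $e$, and we fix a $G$-invariant
special valuation $v=\ord_F$ over $X$.

We choose a component as the \emph{root}, so that every branch hanging from it has genus at most $g/2$.
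If a branch has genus $g/2$ and even degree, we move the root to the adjacent component in that branch.
Each node now has an \emph{upper} side, containing the root, and a \emph{lower} side. Since
$\sigma_e\geq0$ and $g\geq3$,
\begin{equation}\label{root}
\text{every lower side has odd degree, and every upper side has genus $\geq2$.}
\end{equation}

\subsection{Prym varieties in the centre}
The next lemma adapts the proof of \cite[Proposition 2.2]{CR} to a product.

\begin{lemma}\label{lefschetz}
Let $M=\prod M_i'$, where $M_i'$ is a moduli space of bundles on $C_i$ with a fixed determinant of odd
degree. Let $f:W\to M$ be a $G$-equivariant morphism from a smooth projective rationally connected
variety. Then $f(W^a)=M^a$ for some $a=(a_i)\in G$ with all $a_i\neq0$.
\end{lemma}
\begin{proof}
Let $\zeta=[Rf_*\cO_W]\in K_G(M)$. Choose $b_i,b_i'\in G_i$ with non-trivial Weil pairing, and put
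$b=(b_i)$ and $b'=(b_i')$. By Fact \ref{prym}, $P=M^b$ is an abelian variety of dimension $n=\sum(g_i-1)$.
The group $T=\prod\langle b_i,b_i'\rangle^\perp$ acts on it as $P[2]$, and $b_i'$ acts as $-1$ on the
$i$-th factor. Let $\mathcal M$ be the pull-back under multiplication by $2$ of a product of symmetric theta
bundles. It is linearised for $T\times\prod\langle b_i'\rangle$.

Let $\eta$ be the difference of the two $b$-eigenparts of $\zeta|_P$. Since $H^*(W,\cO_W)=\C$, the
holomorphic Lefschetz formula for $b$ reads
\[
1=4^{-n}\chi(P,\eta\otimes\mathcal M).
\]
The group $T$ has order $4^n$ and acts freely. So the $T$-invariant part of
$\sum(-1)^kH^k(P,\eta\otimes\mathcal M)$ is a virtual representation of $\prod\langle b_i'\rangle$ of
dimension $1$. The trace of $b'$ on it is odd, hence non-zero. Therefore some $c\in b'T$ has non-zero
Lefschetz number on $\eta\otimes\mathcal M$.

The fixed points of $c$ on $P$ are isolated. So at one of them, say $x$, we have
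$\tr(bc\,|\,\zeta_x)=\tr(c\,|\,\eta_x)\neq0$. Put $a=bc$; all its components are non-zero. As $M^a$ is
connected, $\tr(a\,|\,\zeta_x)\neq0$ for every $x\in M^a$. This trace is the Lefschetz number of $a$ on
the complex $Lf^*\cO_x$, which is supported on $f^{-1}(x)$. Hence $f^{-1}(x)$ meets $W^a$.
\end{proof}

\begin{lemma}\label{base}
The valuation $v$ has a centre $Z$ on $Y$. There are $0\neq a_i\in G_i$ such that the image of $Z$ in $S$
contains $\prod(M_i^s)^{a_i}$.
\end{lemma}
\begin{proof}
The centre $V$ of $v$ on $M_i$ is $G_i$-invariant, and rationally connected by Fact \ref{Kfacts}(d).
Suppose that it misses $M_i^s$. Then $d_i$ is even, $g_i\geq2$, and $V$ lies in the Kummer variety of $J(C_i)$.
The holomorphic $2$-forms of $J(C_i)$ descend to a resolution of $V$ and must vanish there, so $\dim V\leq1$.
Now $G_i$ has no fixed point on the Kummer variety, and each non-zero element has only finitely many.
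So $G_i\simeq(\Z/2)^{2g_i}$ would act faithfully on a rational curve, which is impossible. Thus $v$ has a
centre on $S$, and hence on $Y$.

If $d_i$ is odd, put $H_i=M_i'=M_i$. If $d_i$ is even, let $M_i\leftarrow H_i\to M_i'$ be the Hecke
correspondence at some point of $C_i$, which is a $\bp^1$-bundle over both $M_i^s$ and $M_i'$. Put
$H=\prod H_i$. Pulling $H$ back to the generic point of $F$ gives a product of conic bundles, which is
rationally connected. Let $W$ be a smooth projective $G$-model of it which maps to $H$.

Apply Lemma \ref{lefschetz} to $W\to M$. Since $H^a\to M^a$ is finite and \'etale, the image of $W^a$
contains a component of $H^a$. By Fact \ref{prym}(a), $G$ permutes these components transitively, so the image
is all of $H^a$. Finally, $H^a$ maps onto the set of all tuples $(\pi_*L_i)$ in $\prod M_i$.
\end{proof}

\subsection{Degenerate gluings in the centre}
\begin{proposition}\label{corner}
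Over each point of $\prod(M_i^s)^{a_i}$ there is a point of $Z\cap\bigcap_eD_e$ at which, for every node, the
flag on the upper side is an eigenline.
\end{proposition}
\begin{proof}
Take $B$ as in Fact \ref{Kfacts}(d) and a general $B'\sim_\Q-K_X$. The sections defining them define effective
$\Q$-divisors $B_Y,B_Y'$ on $Y$. The pair $(Y,B_Y+(1-t)B_Y')$ is crepant to $(X,B+(1-t)B')$, so it is lc and $F$
is its only lc place. We have $v(B_Y)-t\,v(B_Y')=v(B)\neq0$. So for small $\epsilon>0$ we can perturb the two
coefficients to get an effective $\Theta\sim_\Q-(1-\epsilon)K_Y$ for which $F$ still has log discrepancy zero.
On a fixed log resolution, all other log discrepancies stay positive. Thus the multiplier ideal of $\Theta$ is
$I_Z$, and $-(K_Y+\Theta)$ is ample over $S$.

Number the nodes so that each comes after all the nodes on its lower side. Let $Y_k\to S$ be the fibre product of
the first $k$ of the $\bp^3$-bundles, and let $Z_k\subset Y_k$ be the image of $Z$. By relative Nadel vanishing,
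the derived direct image of $\cO_Z$ on $Y_k$ is $\cO_{Z_k}$. Hence $Rq_*\cO_{Z_k}=\cO_{Z_{k-1}}$ for the
projection $q:Z_k\to Z_{k-1}$.

Let $V$ be a reduced fibre of $q$. It is connected. For $j>0$ the surjection
$H^j(V,\C)\to\mathrm{Gr}_F^0H^j(V,\C)$ factors through $H^j(V,\cO_V)$, and hence through a stalk of
$R^jq_*\cO_{Z_k}=0$. So
\[
\sum_j(-1)^j\dim\mathrm{Gr}_F^0H^j(V,\C)=1 .
\]
The left side is an alternating sum of the numbers $\chi(\cO)$ over a hyperresolution of $V$, so it is multiplicative
in finite \'etale covers. Therefore every involution of $V$ has a fixed point.

We now lift the given point of $Z_0$ to $Z_1,Z_2,\dots$ in turn. Let $e$ be the $k$-th node and $C_i$ its upper
component. Any earlier node on $C_i$ also has $C_i$ on its upper side. So, by induction, $a_i$ fixes the point already
chosen in $Z_{k-1}$, and we may lift it to a point of $Z_k$ fixed by $a_i$. The fixed points of $a_i$ in the $\bp^3$
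attached to $e$ are exactly the rank one maps whose flag on $C_i$ is an eigenline.
\end{proof}

The points given by the proposition form a closed subset of $Z$. We choose an irreducible component $Z'$ of it which
dominates a component of $\prod(M_i^s)^{a_i}$, and a general point $p\in Z'$.

\section{Vanishing orders at the point $p$}

\subsection{Coordinates and convex bodies}
At $p$, at most one flag on $C_i$ is not an eigenline, namely the one at the node leading to the root. If there is such
a flag, we call it \emph{free}. Let $\cP_i^\circ$ be obtained from $\cP_i$ by forgetting the free flag, if any. The image
$p_i\in\cP_i^\circ$ of $p$ is fixed by $a_i$. Let $\Phi_i$ be the component of the fixed locus through $p_i$.

Choose $b_i\in G_i$ with non-trivial Weil pairing with $a_i$, and put $\Lambda_i=\langle a_i,b_i\rangle$ and
$\Lambda=\prod\Lambda_i$. As $p$ is general, $b_i$ moves $p_i$, unless $C_i$ is an elliptic tail with a free flag.

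At $p_i$ we choose $a_i$-invariant coordinates $t=(t_1,\dots,t_{g_i-1})$ along $\Phi_i$, and anti-invariant normal
coordinates $y=(y_0,\dots,y_{c-1})$. Here $c$ is $2g_i-2$ plus the number of flags in $\cP_i^\circ$. We will fix the
linear part of $y$ in \S\ref{hecke}. For a free flag we add a fibre coordinate $x$ on which $a_i$ acts by $x\mapsto-x$.
Its value $x_0$ at $p$ is neither $0$ nor $\infty$.

We order the monomials $t^\gamma y^\alpha(x-x_0)^z$ by comparing, in turn,
\[
|\alpha|,\qquad\gamma,\qquad\sum l\alpha_l,\qquad-\sum l^2\alpha_l,\qquad\alpha,\qquad z,
\]
where vectors are compared lexicographically. For a non-zero section $f$ on $\cP_i$, let $\nu_i(f)=(\gamma,\alpha,z)$ be
the exponent of its smallest monomial. This is a valuation. Let $\Delta_i$ be the closure of the set of points
$(s,\nu_i(f))/m$ with $m>0$ and $0\neq f\in(R^i_{m,s})^{\Lambda_i}$.

By Fact \ref{verlinde}, every divisor on $\cP_i$ lies in the zero set of an invariant section of some $L_{m,s}$. So the
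poles of any invariant rational section can be cleared, and $\Delta_i$ is a convex body of full dimension. The same fact
shows that $R^i_{m,s}\neq0$ when all $s_e\in\{0,2m\}$, so $\Delta_i$ projects onto the cube $[0,2]^{n_i}$.

Let $\Delta$ be the fibre product of the $\Delta_i$ over the coordinates $s_e$. Since each $\Delta_i$ projects onto its cube,
$\Delta$ is the Newton--Okounkov body of the tuples $(s,(\nu_i))$ occurring in $R^\Lambda$. So these tuples, divided by $m$,
become equidistributed in $\Delta$ \cite{KK}.

Multiplication by fixed semi-invariant sections embeds $R^\Lambda$ in each non-zero $\Lambda$-eigenspace of $R$, and conversely.
Hence the limit distributions of $v/m$ and of $s/m$ are the same on $R^\Lambda$ as on $R$. These statements also hold for one
side of a node. Our aim in this section is the following.

\begin{proposition}\label{bary}
Each of the coordinates $\alpha_l$ and $z$ has mean less than $1$ on $\Delta$.
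\end{proposition}

\subsection{Hecke lines}\label{hecke}
Fix $i$, and let $\pi_*L$ be the bundle underlying $p_i$. The cotangent space at $p_i$ consists of parabolic Higgs fields
$\phi$. The conormal space of $\Phi_i$ consists of those which are off-diagonal with respect to the eigenlines. Such a field is
given by one section $\tilde\phi$ of a line bundle on $\tilde C$.

For $\tilde o\in\tilde C$, let $\tilde o'$ be the other point in its fibre. A Hecke line joins $p_i$ to
$\pi_*L(\tilde o-\tilde o')$. Its tangent vector $\eta(\tilde o)$ at $p_i$ pairs with $\phi$ by evaluating an off-diagonal entry
at $\pi(\tilde o)$. Hence these vectors span the normal space. For a local parameter $\tau$ at a general point of $\tilde C$, the
first $c$ Taylor coefficients of $\eta$ form a basis of that space. We choose $y$ so that
\[
\eta(\tau)=\sum_{l<c}\tau^l\partial_l+O(\tau^c),\qquad\partial_l=\partial/\partial y_l .
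\]

\begin{lemma}\label{box}
If $c\geq2$, then $\alpha_l+\alpha_{l+1}\leq2$ on $\Delta_i$ for $0\leq l\leq c-2$. If $c=1$, then $\alpha_0\leq s_e$ on $\Delta_i$
for some node $e$.
\end{lemma}
\begin{proof}
Let $f\in R^i_{m,s}$ be invariant, with $\nu_i(f)=(\gamma,\alpha,z)$. It vanishes to order $j=|\alpha|$ over $\Phi_i$, and so also
over $b_i\Phi_i$.

If $c=1$, then $g_i=1$ and $y_0$ is a coordinate on $\bp(E_e)$ for some $e$. The section has degree $2s_e$ on this line and vanishes
to order $j$ at both eigenlines. So $j\leq s_e$.

Let $c\geq2$. By Fact \ref{prym}(a), $f$ has multiplicity at least $j$ at both ends of each Hecke line as above, starting from any
point over $\Phi_i$. Near such a line, the Hecke correspondence has a chart $U\times\bp^1$ which is smooth over $\cP_i$, with the ends
at $(0,0)$ and $(0,\infty)$. On it, $f=\sum_{k=0}^{4m}f_k\lambda^k$ with $f_k\in\cO(U)$. The condition at $\infty$ says that
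$\ord_0f_k\geq j-(4m-k)$. A term of total degree $j$ at $(0,0)$ has $\ord_0f_k=j-k$, and therefore $k\leq2m$.

Let $f'(y,x)$ be the coefficient of $t^\gamma$ in the part of $f$ of degree $j$ in $y$. We have shown that
\[
\eta(\tau)^{2m+1}f'=0\qquad\text{for all }\tau .
\]
We conclude as in \cite{FS}. Each monomial $\partial_l^{k}\partial_{l+1}^{2m+1-k}$ is the largest one, in our order, in some Taylor
coefficient of $\eta(\tau)^{2m+1}$. Suppose that $\alpha_l+\alpha_{l+1}>2m$. Multiplying such a coefficient by a monomial, we get an
operator of degree $j$ which kills $f'$ and has largest monomial $\partial^\alpha$. This is impossible, because $y^\alpha$ is the smallest
monomial of $f'$.
\end{proof}

\subsection{Differentiation in the normal directions}
\begin{lemma}\label{down}
If a point lies in $\Delta_i$, then so does any point obtained by decreasing one coordinate $\alpha_l$ to a non-negative value.
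\end{lemma}
\begin{proof}
For $o\in C_i$ not a node, let $Q_o$ be the quadratic form $\phi\mapsto\tr\phi(o)^2$ on the cotangent bundle. Fix an invariant section
$\theta_0$ of $\omega_{\cB_i}^{-m_0}$, with $m_0>0$, which does not vanish at $p_i$.

We first construct operators whose symbols are polynomials in the $Q_o$. Where \cite{CR} uses the Hitchin connection, we use the coset
construction of \cite{GKO}. Let $f\in R^i_{m,s}$, and put $k=4m$ and $k'=4m_0$. Pull $f$ and $\theta_0$ back to the stack of bundles
trivialised on the formal disc at $o$. There the affine Lie algebra of $\mathfrak{sl}_2$ acts on sections, and $f,\theta_0$ are vacuum
vectors of levels $k,k'$ \cite{BL,LS}. For an orthonormal basis $J^r$ of $\mathfrak{sl}_2$ put
\begin{multline*}
\Omega_o=\sum_r\Big(k'(k'+2)\,J^r_{-1}J^r_{-1}\otimes1-2(k+2)(k'+2)\,J^r_{-1}\otimes J^r_{-1}\\
+k(k+2)\,1\otimes J^r_{-1}J^r_{-1}\Big).
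\end{multline*}
We have $J_1^{r'}J_{-1}^rf=k\delta_{rr'}f$ and $J_1^{r'}\sum_rJ^r_{-1}J^r_{-1}f=2(k+2)J^{r'}_{-1}f$. It follows that
$\Omega_o(f\otimes\theta_0)$ is killed by the diagonal action of all $J^r_0$ and $J^r_1$, and so of all $J_n^r$ with $n\geq0$.

The actions at distinct points $o_1,\dots,o_n$ commute. So the restriction of $\Omega_{o_1}\cdots\Omega_{o_n}(f\otimes\theta_0)$ to the diagonal
descends to $\cP_i$. This defines a global differential operator $L_{m,s}\to L_{m+m_0,s}$ of order $2n$, whose symbol is a non-zero multiple of
$\theta_0Q_{o_1}\cdots Q_{o_n}$. Products over distinct points span all polynomials of degree $n$ in the $Q_o$. Taking linear combinations and
averaging, we get a $\Lambda_i$-equivariant operator $\mathcal D_Q$ with symbol $\theta_0Q$, for each homogeneous polynomial $Q$ in the $Q_o$.

On the conormal space of $\Phi_i$ at $p_i$ we have $Q_o=2\tilde\phi(\tilde o)\tilde\phi(\tilde o')$. As $\tilde C$ is irreducible, these forms
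have no common zero except the origin. So the even part of $\C[\partial_0,\dots,\partial_{c-1}]$ is generated, as a module over the polynomials in
the $Q_o$, by finitely many forms $P_1,\dots,P_q$.

We may assume that $c\geq1$, so that $b_i$ moves $p_i$. Choose a small invariant affine neighbourhood $U$ of $p_i$ in $\cP_i^\circ$. Vector fields
on $U$ lift to the preimage of $U$ in $\cP_i$. They act there on all the $L_{m,s}$, by Lie derivative on the bundle $T_e$ of the free flag and by fixed
connections on the other generators. Choose a polynomial in these vector fields whose normal symbol at $p_i$ is $P_r$ and whose symbol at $b_ip_i$ is zero.
Averaging and rescaling gives an equivariant operator $\mathcal P_r$ with normal symbol $P_r$ over $p_i$. Its poles are bounded independently of $m$ and $s$.

Now let $f$ be invariant with $\nu_i(f)=(\gamma,\alpha,z)$, and let $N\leq\alpha_l$ be even. Write $\partial_l^N=\sum P_rQ^{(r)}$ on the conormal space, and put
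\[
\hat f=\sum_r\mathcal P_r\big(\theta_0^{-1}\mathcal D_{Q^{(r)}}f\big).
\]
This operator has order at most $N$, and its normal symbol at $t=0$ is $\partial_l^N$. Hence $\nu_i(\hat f)$ is obtained from $\nu_i(f)$ by subtracting $N$ from
$\alpha_l$. The poles of $\hat f$ are bounded independently of $f$, $m$, $s$ and $N$, so a fixed invariant section clears them. Applying this to high powers
of $f$ proves the lemma.
\end{proof}

By Lemmas \ref{box} and \ref{down}, almost every chord of $\Delta$ in the direction $\alpha_l$ is an interval $[0,\ell]$ with $\ell<2$. This proves
Proposition \ref{bary} for the coordinates $\alpha_l$.

\subsection{The free flag}\label{freeflag}
Suppose that $C_i$ has a free flag at the node $e$. Write $s=s_e$, and put $\mu=s/2$ on $\Delta$. For an invariant section $f$ with
$\nu_i(f)=(\gamma,\alpha,z)$, the coefficient of $t^\gamma y^\alpha$ is a binary form $f_0(x)$ of degree $2s$ which is even or odd. So it vanishes to
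order $z$ at both $x_0$ and $-x_0$, and $z\leq s$. This is not enough, since the mean of $s$ is at least $1$.

If $C_i$ is an elliptic tail, all binary forms of degree $2s\leq4m$ occur. Then $z$ is uniformly distributed on $[0,s]$ or on $[0,s/2]$, according to the size
of the orbit of $x_0$, and its mean is less than $1$. We now exclude this case, so that $b_i$ moves $p_i$.

Let $\Delta^-$ be the fibre product of the bodies $\Delta_j$ over the lower side of $e$. Write its points as $(s,z,w)$. Let $\Delta^0$ be the body in the space of
the $w$ which is defined in the same way from the sections with $s=0$. Let $\rho(s,z)$ be the volume of the fibre of $\Delta^-$ over $(s,z)$, and let $\rho_0$ be
the volume of $\Delta^0$.

\begin{lemma}\label{git}
We have $\rho(s,z)\leq\rho_0$ almost everywhere on $\{z>s/2\}$. Moreover $\int_0^s\rho(s,z)\,dz\geq\rho_0s-O(s^2)$ as $s\to0$.
\end{lemma}
\begin{proof}
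If $z\geq s/2$, then no root of $f_0$ has multiplicity greater than $s$. So $I(f_0)\neq0$ for some $SL_2$-invariant polynomial $I$ of degree $N>0$. Applying $I$
to $f$ along the fibres of $\cP_i\to\cP_i^\circ$ gives an invariant section with $s=0$, whose other degrees and exponents are $N$ times those of $f$. This proves
the first claim.

Let $U$ be as in the proof of Lemma \ref{down}. Choose a section of $T_e^2$ over $U$ which is zero on the fibre over $b_ip_i$ and equals $x^2$ on the fibre over
$p_i$. Average it over $\Lambda_i$ and clear its poles by an invariant section from $\cP_i^\circ$. This gives a point of $\Delta_i$, and hence of $\Delta^-$, with
$s>0$ and $z=0$. Using $(x^2-x_0^2)^2$ in place of $x^2$ gives a point with $z=s>0$. The convex hull of these two points and $\{(0,0)\}\times\Delta^0$ lies in
$\Delta^-$. So $\rho(s,z)\geq\rho_0-O(s)$ for $0\leq z\leq s$.
\end{proof}

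Let $h$ be the genus of the lower side, and let $\hat\varphi=\varphi_h/\varphi_h'(0)$. By \eqref{root}, $\int\rho\,dz$ is proportional to $\hat\varphi(\mu)$. We scale
the measure so that it equals $2\hat\varphi(\mu)$. Then Lemma \ref{git} gives $\rho_0\leq1$, and
\[
\int_0^sz\rho\,dz\ \leq\ \frac s2\int_0^s\rho\,dz+\int_{s/2}^s\Big(z-\frac s2\Big)dz\ =\ 2\mu\hat\varphi(\mu)+\frac{\mu^2}2 .
\]
Let $\psi^*$ be the density of the upper side. The mean of $z$ on $\Delta$ is therefore less than $1$ provided that
\begin{equation}\label{need}
\int_0^1\psi^*(\mu)\Big((1-\mu)\hat\varphi(\mu)-\frac{\mu^2}4\Big)d\mu>0 .
\end{equation}

By Lemma \ref{ratio}, $\hat\varphi\geq\frac1\pi\sin\pi\mu\geq\mu(1-\mu)$. So the bracket is at least $\mu\big((1-\mu)^2-\mu/4\big)$, which changes sign once on
$(0,1)$, from positive to negative.

The ratio $\psi^*/\varphi_2$ is non-increasing. If $\psi^*=\varphi_{h'}$, this follows from Lemma \ref{ratio}, as $h'\geq2$. If $\psi^*(\mu)=\varphi_{h'}(1-\mu)$, the
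same lemma shows that both $\psi^*/\sin\pi\mu$ and $\sin\pi\mu/\varphi_2$ are non-increasing. Hence \eqref{need} follows from
\[
\int_0^1\mu^2(1-\mu^2)\Big((1-\mu)^2-\frac\mu4\Big)d\mu=\frac13-\frac9{16}+\frac38-\frac17=\frac1{336}>0 .
\]
This completes the proof of Proposition \ref{bary}.

\section{K-stability of the degeneration}

We keep the setting of the last two sections. Let $u_e$ be a local equation of $D_e$. We extend the coordinates $t,y,x$ of all the components from $\bigcap D_e$ to
$Y$; together with the $u_e$ they are coordinates at $p$. Since $p$ is general in $Z'$, the centre $Z$ contains an analytic germ $\{u=0,\ y=0,\ x=x(t)\}$ through $p$.

We order monomials lexicographically by the exponents of the $u_e$, then by the numbers $|\alpha|$ of all the components, then by all the $\gamma$, and then by the
remaining data for each component in turn. By \S\ref{model}, the smallest monomials of the elements of $R_m^\Lambda$ correspond exactly to the tuples $(s,(\nu_i))$ used
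to define $\Delta$. The exponent of $u_e$ is $2m-s_e$.

\begin{lemma}\label{lct}
Let $0\neq f\in\cO_{Y,p}$. If all exponents of $u$, $y$ and $x-x_0$ in its smallest monomial are at most $N$, then $v(f)\leq N\,A_Y(v)$.
\end{lemma}
\begin{proof}
Fix $\lambda>0$ with $\lambda N<1$. We repeatedly use the fact that integrability of $|f|^{-2\lambda}$ near a compact set is an open condition on $f$ \cite{DK}.

Let $f_1$ be the part of $f$ which is smallest for the exponents of $u$ and the numbers $|\alpha|$. Let $f_2(u,y,x)$ be the coefficient in $f_1$ of the smallest power of $t$.
Rescaling $y$ and $x-x_0$ degenerates $f_2$ to its smallest monomial. So $|f_2|^{-2\lambda}$ is integrable near $(0,0,x_0)$.

Next, $f_2$ is a limit of multiples of the restrictions of $f_1$ to slices $t=t^*$, as $t^*\to0$ along a monomial curve. For small $t^*$, the restriction of $|f_1|^{-2\lambda}$
to the slice is thus integrable near the point $p'\in Z$ given by $u=y=0$, $t=t^*$ and $x=x(t^*)$. By the Ohsawa--Takegoshi theorem, $|f_1|^{-2\lambda}$ is integrable near $p'$ in $Y$.

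Finally, a rescaling of $u$ and $y$ fixes $p'$ and degenerates $f$ to $f_1$. So $(Y,\lambda\dv f)$ is klt at $p'\in Z$, and $\lambda v(f)<A_Y(v)$.
\end{proof}

\begin{proposition}\label{positive}
Suppose that all $\sigma_e\geq0$, and let $v$ be a $G$-invariant special valuation. Then $\beta(v)\geq0$. Equality holds only if $v$ is a multiple of $\ord_{D_e}$ for a node with $\sigma_e=0$.
\end{proposition}
\begin{proof}
As in \cite{AZ}, choose a basis of $R_m^\Lambda$ compatible with both $v$ and the monomial order. Let $f$ be the product of its elements, viewed as a function near $p$, and put
$n_m=m\dim R_m^\Lambda$. By \eqref{beta},
\[
v(f)/n_m\longrightarrow A_Y(v)-\beta(v).
\]
The exponents in the smallest monomial of $f$, divided by $n_m$, tend to the corresponding means over $\Delta$. For $y$ and $x-x_0$ these are less than $1$, by Proposition \ref{bary}. For
$u_e$ the mean is $1-\beta(\ord_{D_e})$. By Proposition \ref{sign} this is less than $1$ if $\sigma_e>0$, and equal to $1$ if $\sigma_e=0$. Choose $b<1$ larger than all those means which are less than $1$.

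If all $\sigma_e>0$, Lemma \ref{lct} gives $\beta(v)\geq(1-b)A_Y(v)>0$.

If $\sigma_e=0$, put $u_e$ first in the order. Then $f=u_e^kf'$ with $k/n_m\to1$, and $u_e$ does not occur in the smallest monomial of $f'$. Apply Lemma \ref{lct} to $u_e^Nf'$ with
$N=\lceil bn_m\rceil$. In the limit we get
\[
\beta(v)\geq(1-b)\big(A_Y(v)-v(D_e)\big).
\]
As $D_e$ is smooth, the right side is non-negative, and it vanishes only for multiples of $\ord_{D_e}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Part (1) is Proposition \ref{fano}. If some $\sigma_e<0$, then $X$ is K-unstable by Proposition \ref{sign}. If all $\sigma_e\geq0$, it is K-semistable by Proposition \ref{positive} and
Fact \ref{Kfacts}(a). If all $\sigma_e>0$, it is K-polystable by Fact \ref{Kfacts}(b).

Suppose that $X$ is K-semistable and $\sigma_e=0$, so that $\beta(\ord_{D_e})=0$. If $X$ were K-polystable, then $\ord_{D_e}$ would come from a one-parameter subgroup. Since $G$ is finite and
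preserves the valuation, the subgroup can be chosen to commute with $G$. Its inverse would give a second $G$-invariant special valuation with $\beta=0$, contradicting Proposition \ref{positive}.
So $X$ is not K-polystable. By Fact \ref{Kfacts}(b) and Proposition \ref{positive}, its K-polystable degeneration is given by $\ord_{D_e}$, and is therefore $\Proj\gr_eR$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{limit}]
Choose a component all of whose branches have genus at most $g/2$. Working inwards from the tails, choose the degrees on the other components so that each side not containing the chosen component
has odd degree. Use the chosen component to make the total degree $d$. Then \eqref{star} holds and all $\sigma_e\geq0$.

After an \'etale base change, $\xi$ extends to the family of curves. The varieties $SU_{\Sigma_t}(2,L_t)$ depend only on the parity of $d$, so we may take $L_t$ to be this extension. Now apply
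Theorem \ref{main}, together with the openness of K-semistability and the separatedness of the K-moduli space \cite{BX,Xu}. The last assertion follows from \cite{CR} and \cite{LWX1}.
\end{proof}

\section{Torelli type theorem for the K-polystable limit}

Let $C=C_1\cup C_2$ and $\xi$ be as in Theorem \ref{torelli}. If $\deg\xi$ is even, then $d_1$ and $d_2$ are both odd and $Y$ is projective. In this case we put $\overline Y=Y$.

If $\deg\xi$ is odd, we may assume that $d_1$ is odd, $d_2$ is even and $g_2>g_1$. Then we let $\overline Y$ be the component of the Nagaraj--Seshadri space with these parities. It is smooth and
projective, and it has a morphism $q$ to $M_1\times M_2$ with $q^{-1}(S)=Y$. The complement of $Y$ has codimension $g_2-1\geq2$ (see \cite{NS} and \cite[\S3]{Ba}).

In both cases we write $q:\overline Y\to M_1\times M_2$ for the projection. The closure $D$ of $D_e$ is a product $P_1\times P_2$. Here $P_i$ is the moduli space of parabolic bundles on $(C_i,e)$ with
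small weights, which is the Hecke correspondence $M_i\leftarrow P_i\to M_i'$ at $e$ \cite[\S\S3 and 5]{Ba}.

\begin{lemma}\label{crepant}
The divisor $-K_{\overline Y}$ is nef and big. It defines a crepant resolution $\overline Y\to X$ whose only exceptional divisor is $D$.
\end{lemma}
\begin{proof}
The complement of $M_i^s$ in $\cB_i$ has codimension at least $2$. So \eqref{PW} and \S\ref{model} give
\[
R_m=H^0(Y,-mK_Y)=H^0(\overline Y,-mK_{\overline Y}).
\]
We have $-K_{\overline Y}=q^*(-K_{M_1\times M_2})+2D$, since this holds on $Y$. Its restriction to $D$ is $L_{1,2}\boxtimes L_{1,2}$, which is the pull-back of $-K_{M_1'\times M_2'}$. So
$-K_{\overline Y}$ is nef. It is big, and the morphism to $X$ which it defines contracts $D$.

A contracted curve not contained in $D$ must lie in a fibre of $q$. It cannot meet $Y$, because $-K_Y$ is ample over $S$. Hence no other divisor is contracted.
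\end{proof}

\begin{proof}[Proof of Theorem \ref{torelli}]
Part (1) is contained in Lemma \ref{crepant}. The lemma also shows that $\ord_D$ is the only exceptional divisorial valuation over $X$ of discrepancy zero. So $X$ determines the graded ring
$\gr_eR$ with both its gradings. The subring on which $s=m$ is $\bigoplus H^0(D,-mK_D)$. The class $-K_{P_i}=L_{1,1}$ is ample, being half the sum of the pull-backs of $-K_{M_i}$ and $-K_{M_i'}$.
Therefore $X$ determines $D$.

An isomorphism $X(C,\xi)\simeq X(C',\xi')$ thus gives $P_1\times P_2\simeq P_1'\times P_2'$. Every line bundle on $P_1\times P_2$ is an exterior product, so the projection to $P_j'$ is a product of
contractions of $P_1$ and $P_2$. Now $P_j'$ has Picard number $2$ and dimension at least $4$, and both its extremal contractions lower the dimension by one. So it is not a non-trivial product. Hence
the projection factors through a contraction $P_i\to P_j'$, which is an isomorphism because the Picard numbers agree.

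After renumbering we have $P_i\simeq P_i'$ for $i=1,2$. By \cite[Theorem 2.1]{BBD}, the variety $P_i$ determines the pointed curve $(C_i,e)$. Hence $C\simeq C'$.
\end{proof}

\section{Appendix}

Here we prove part (1) of Theorem \ref{main}. Let $\gr R$ be the ring \eqref{PW} with the product of sections on $\prod\cP_i$. It is the graded ring of the filtration of $R$ by $\sum s_e$. The idea of
adding marked points in the next proof comes from \cite{MY}.

\begin{lemma}\label{cox}
The ring $\gr R$ is finitely generated, and $\Proj\gr R$ is normal and of klt type.
\end{lemma}
\begin{proof}
Add marked points to $C_i$ until their total number $n$, counting the nodes, is odd and at least $3$. Give them all the weights $(0,1/2)$. Then semistable parabolic bundles are stable.

Consider the parabolic bundles having a line subbundle $L$, with quotient $L'$, which contains exactly $k$ of the flags. They have codimension at least $\deg L-\deg L'+k+g_i-1$. If $L$ destabilises,
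this number is at least $g_i-1+n/2>1$. So sections on the stack are the same as sections on the smooth projective moduli space $N_i$.

The anticanonical bundle of $N_i$ is the parabolic determinant bundle for these weights, so it is ample \cite{Pa}. Thus $\prod N_i$ is Fano, and its Cox ring is finitely generated and log terminal
\cite{GOST}. Now $\gr R$ is the part of this Cox ring graded by a subgroup of the Picard group, so it is the ring of invariants of a diagonalisable group. Reductive quotients of varieties of klt type
are of klt type \cite{BGLM}, and the lemma follows.
\end{proof}

\begin{proposition}\label{fano}
The variety $X$ is a klt Fano variety birational to $\cB$, and this identifies $R_m$ with $H^0(X,-mK_X)$ for divisible $m$. For a family as in Theorem \ref{main}(1), $X$ is a $\Q$-Gorenstein limit of
the $SU_{\Sigma_t}(2,L_t)$.
\end{proposition}
\begin{proof}
By Lemma \ref{cox}, $R$ is finitely generated. It is a normal domain, since $\cB$ is smooth and irreducible.

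Every $(C,\xi)$ is the special fibre of some family as in the statement. Let $A$ be the local ring of the base, with uniformiser $\varpi$ and fraction field $K$. Let $\cB_A$ be the relative stack, which
is smooth over $A$, and put $\mathcal R_m=H^0(\cB_A,\omega_{\cB_A/A}^{-m})$. This is the set of sections over $K$ which have no pole along $\cB$. After completing $A$, it becomes contained in the unit
ball of a norm on a finite-dimensional vector space. So it is a free $A$-module of finite rank, and this rank is the Verlinde number in genus $g$.

By \eqref{PW} and Fact \ref{verlinde}, $\dim R_m$ is the same number. Hence the injection $\mathcal R_m/\varpi\to R_m$ is bijective. By Nakayama's lemma $\bigoplus\mathcal R_m$ is finitely generated. Its
$\Proj$ is a normal flat $A$-scheme $\mathcal X$, with special fibre $X$ and with the moduli space as generic fibre.

The prime divisors $X\subset\mathcal X$ and $\cB\subset\cB_A$ define the same valuation on ratios of sections, and the general bundle on $C$ is simple. So $\mathcal X$ and $\cB_A$ agree at the generic
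points of their special fibres. In particular $X$ is birational to $\cB$. The identification of $\cO(m)$ with $-mK_{\mathcal X/A}$ holds there and on the generic fibre, hence in codimension one. So
$-K_{\mathcal X/A}$ is $\Q$-Cartier and ample. Restricting to the smooth locus of $X$ gives $\cO_X(m)=\cO_X(-mK_X)$ for divisible $m$.

Finally, the Rees construction degenerates $X$ to $\Proj\gr R$. The special fibre is a normal principal prime divisor, so the same identification extends across it. Thus $\Proj\gr R$ is $\Q$-Gorenstein
and of klt type, and so it is klt. By inversion of adjunction $X$ is klt.
\end{proof}

\end{document}
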